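# Instanton Floer homology, sutures, and triple intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the sutured instanton homology of every balanced sutured manifold, with an arbitrary bundle, from Heegaard Floer theory. It is the homology of the sutured Floer complex with one extra term in the differential: a universal constant times the triple intersection form on $H_2$. More generally, we give chain-level axioms for a Floer-type theory and prove that they determine its sutured homology up to this one constant. The proof identifies the instanton category of a surface with a twist of the Fukaya category of its symmetric product, and then uses the mapping class group to find the twist.

**Contents.** 1. Introduction. 2. Axioms for Floer-type theories. 3. Arcs and modules. 4. Rigidity of the arc category. 5. The twist and the triple intersection form.

## 1. Introduction

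A balanced sutured manifold carries two Floer homologies of very different origin. Juhász's $SFH$ [Ju1] is defined from a Heegaard diagram and can be computed by an algorithm. Kronheimer and Mrowka's $SHI$ [KM1] is defined by gauge theory and sees $SU(2)$-representations. The following relation between them was proposed.

**Conjecture 1.1** ([KM1, Conjecture 7.24]). $SHI(M,\gamma)\cong SFH(M,\gamma;\mathbb C)$.

Li and Ye [LY] proved that the graded Euler characteristics agree, by showing that three axioms determine them. Baldwin, Li and Ye [BLY] bounded $\dim SHI$ by the number of generators of an admissible diagram. The conjecture has been checked in families, for example in [ABDS, LPS]. Tang and Ye [TY] describe a plan for a spectral sequence from the sutured Floer complex to $SHI$.

In this paper we compare the homologies themselves, with no hypothesis on $M$ or on the bundle. The answer involves one more invariant of $M$. Put $V=H_2(M;\mathbb C)$, and let $\tau_M\in\Lambda^3V^*$ be the triple intersection form of closed surfaces in $M$. For the complement of a ball in a closed manifold, this is the triple cup product.

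Let $w\subset M$ be a mod 2 one-cycle. Define $SHI(M,\gamma,w)$ by adding $w$ to the cycle that determines the bundle on a closure. Let $\underline{SFC}(M,\gamma)$ be the sutured Floer complex over $\mathcal R=\mathbb C[H_2(M)]$, with the canonical signs of [AM]. Let $\mathcal O$ be the completed symmetric algebra of $V$, on which $\xi\in H_2(M)$ acts by $(-1)^{w\cdot\xi}e^{\xi}$. Choose a basis $z_i$ of $V$, and let $\iota_i$ be contraction of $\Lambda^*V$ with the dual basis. For $\lambda\in\mathbb C$, define the complex
$$C_\lambda(M,\gamma,w)=\underline{SFC}(M,\gamma)\otimes_{\mathcal R}\mathcal O\otimes\Lambda^*V,\qquad D_\lambda=\partial+\delta+\lambda\,\iota_{\tau_M},$$
where
$$\delta=\sum_i z_i\iota_i,\qquad \iota_{\tau_M}=\sum_{i<j<l}\tau_M(z_i,z_j,z_l)\,\iota_i\iota_j\iota_l .$$
Since $\delta$ is the Koszul differential, $C_0$ computes $SFH(M,\gamma;\mathbb C_w)$, where $\mathbb C_w$ is the sign character given by $w$.

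**Theorem 1.2.** *There is a constant $\lambda\in\mathbb C$ such that, for every balanced sutured manifold $(M,\gamma)$ and every $w$,*
$$SHI(M,\gamma,w)\cong H_*\big(C_\lambda(M,\gamma,w)\big)$$
*as relatively $\mathbb Z_2$-graded vector spaces.*

In particular, the theorem computes the framed instanton homology $I^\sharp(Y,w)$ of every closed 3-manifold. The complex $C_\lambda$ splits over spin$^c$ structures. We write $H_{\mathfrak s}$ for the homology of a summand, and regard $c_1(\mathfrak s)$ as an element of $V^*$.

**Corollary 1.3.**

1. *If $c_1(\mathfrak s)=0$, there is a spectral sequence from $SFH(M,\gamma,\mathfrak s;\mathbb C_w)$ to $H_{\mathfrak s}$ whose first differential is $\lambda\iota_{\tau_M}$.*
2. *If $\tau_M$ vanishes on the kernel of $c_1(\mathfrak s)$, then $H_{\mathfrak s}\cong SFH(M,\gamma,\mathfrak s;\mathbb C_w)$.*
3. *If $b_2(M)\le 3$, then $\dim SHI(M,\gamma,w)\le\dim SFH(M,\gamma;\mathbb C_w)$.*

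Term (2) includes the case $\tau_M=0$, which covers all link complements in $S^3$.

**Remark 1.4.** We do not determine $\lambda$. For the summands with $c_1(\mathfrak s)=0$, rescaling shows that it only matters whether $\lambda$ is zero. We also do not compare the splitting by $\mathfrak s$ with the gradings that surfaces induce on $SHI$.

In Section 2 we strengthen the axioms of [LY] to the chain level. Theorem 1.2 is a special case of the following categorified form of their uniqueness theorem.

**Theorem 1.5.** *For every Floer-type theory in the sense of Definition 2.1, there is $\lambda\in\mathbb C$ such that $SH(M,\gamma,w)\cong H_*(C_\lambda(M,\gamma,w))$ for all $(M,\gamma,w)$.*

Here is the idea of the proof. A Floer-type theory assigns an $A_\infty$-category to a Heegaard surface $\Sigma$. As in bordered Floer theory [LOT, Au], exact triangles express everything in terms of tuples of arcs. We choose a very fine system of arcs. Then every morphism space between generators has dimension at most one, and tautness decides which products are nonzero.

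We show that such data determine the category up to a twist by even cohomology classes of the Jacobian torus of $\Sigma$. For a Heegaard diagram, this twist becomes a higher local system on the Floer complex. Its class is equivariant under the mapping class group, and Johnson's theorem on the Torelli group leaves only a multiple of $\tau_M$.

Categories of 3-manifolds with boundary in instanton theory go back to Fukaya; see [Fu], and [Ye] for an $\infty$-categorical treatment of families of metrics. Comparing $A_\infty$-structures by obstruction theory is a familiar method from the work of Seidel [Se]. Terms involving cup products of one-dimensional classes also occur in the physical account of Donaldson theory [MM].

**Conventions.** Sutured manifolds are connected and oriented. Complexes are $\mathbb Z_2$-graded and over $\mathbb C$ unless stated otherwise. Isomorphisms of objects are allowed an overall shift. Tensor products and morphism complexes of modules are derived, and we pass freely between $A_\infty$ and dg models.

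**Organization.** Section 2 states and verifies the axioms. Section 3 reduces any theory to a finite category of arcs. Section 4 proves that this category is a twist of the Heegaard Floer one. Section 5 computes the twist and proves the results above.

## 2. Axioms for Floer-type theories

In this section, we state the axioms and check them for instanton theory and Heegaard Floer theory.

### 2.1. The axioms

Let $S$ be a compact connected oriented surface with nonempty boundary, and fix $k$. A **cut system** $X$ is an isotopy class of $k$ disjoint simple closed curves with connected complement. Each curve has a sign, which is $+1$ unless stated otherwise. The signs define a character of the span $\Gamma_X\subset H_1(S)$.

Two cut systems form a diagram of a balanced sutured manifold $M(X,Y)$. We equip it with any cycle $w=w_X+w_Y$, where each summand lies in its own compression body and meets the compressing disks oddly exactly for the negative curves.

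Three cut systems form a **triad** if they share $k-1$ signed curves, and their remaining curves meet pairwise once in a one-holed torus disjoint from the shared ones. A triad is cyclically ordered as in the surgery exact triangle.

**Definition 2.1.** A **Floer-type theory** consists of two things. The first is an invariant $SH(M,\gamma,w)$, a finite-dimensional relatively $\mathbb Z_2$-graded vector space unchanged by attaching product 1-handles. The second is, for each $S$ and $k$, a cohomologically unital $A_\infty$-category whose objects are the cut systems. They satisfy the following axioms.

**A1. Morphisms.** We have $\operatorname{Hom}(X,Y):=H\hom(X,Y)\cong SH(M(X,Y),w)$.

- **A1-1.** If $M$ is a handlebody, then $SH(M,\gamma,w)$ is $0$ when $(M,\gamma)$ is not taut, and is $\mathbb C$ when it is a product.
- **A1-2.** If $X$ and $Y$ define the same compression body, then $\operatorname{Hom}(X,Y)$ has dimension $2^k$ when their characters agree, and is $0$ otherwise.

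**A2. Exact triangle.** Given a triad with signs on all curves except one of the three unshared ones, the last sign can be chosen so that the triad forms an exact triangle of twisted complexes.

**A3. Naturality.** Every diffeomorphism $\phi$ of $S$ fixing $\partial S$ induces an autoequivalence taking each $X$ to $\phi X$, up to shift.

### 2.2. Instanton theory

Glue a connected surface of large genus to $S$ to get a closed surface $F$. Let $R$ be a closed surface of genus $g(F)-k$. Fix a $U(2)$-bundle on $F\sqcup R$ of degree one on each component. We first allow as an object any connected 3-manifold $U$ bounded by $F\sqcup R$, with an extension of this bundle. The closed manifold $Y_{01}=-U_0\cup U_1$ is then admissible, so it has an instanton chain complex.

Given $U_0,\dots,U_d$, take the product of $F\sqcup R$ with a $(2d+2)$-gon, and attach the manifolds $U_i\times I$ along alternate sides. The result is a cobordism $W_{0\dots d}$ from $\bigsqcup Y_{i-1,i}$ to $Y_{0d}$. It contains connected separating hypersurfaces $Y_{ij}$, which are disjoint when the corresponding diagonals do not cross.

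By induction on $d$, choose families of broken metrics and perturbations, parametrized by associahedra and restricting to products of earlier families on the faces. There are no reducibles. Counting instantons over these families defines operations $m_d$. The boundary formula for a family of broken metrics [KM2, §3.9] gives the $A_\infty$-relations.

The signs are fixed as follows. Each $W_{0\dots d}$ has a graded orientation line $o_{0\dots d}$, and gluing gives associative isomorphisms between these lines. Fix a base object $*$ and put $\ell_{ij}=o_{*ij}$. Cutting $W_{*0\dots d}$ in two ways gives
$$o_{0\dots d}\cong \ell_{01}\otimes\cdots\otimes\ell_{d-1,d}\otimes\ell_{0d}^{-1},$$
compatibly with gluing. After tensoring each instanton complex with its line, the $m_d$ have canonical signs and the correct parities. Changing $*$ only shifts objects.

A cobordism from $U_0$ to $U_1$ relative to the boundary is a 4-manifold bounded by $Y_{01}$. Its relative invariant is a morphism, and composition with this morphism is the cobordism map. In particular $U\times I$ gives a unit. Any two choices of metrics and perturbations extend to a category with two copies of each object, so the category is independent of these choices.

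**Lemma 2.2.** *Three Dehn fillings $U_0,U_1,U_2$, whose bundles form a surgery triad in the sense of [Sc, Theorem 2.1], form an exact triangle.*

*Proof.* Let $f_1,f_2$ be the morphisms given by the two 2-handle cobordisms. The composite cobordism contains a 3-sphere bounding a punctured $\overline{\mathbb{CP}}{}^2$ with nontrivial bundle. An instanton on that piece has index at least $-1$, and gluing along the sphere adds $3$. Hence a face of dimension at most one that is broken along the sphere contributes nothing to the counts below. So a path of metrics from the one defining $m_2(f_2,f_1)$ to one broken along the sphere gives a null-homotopy $h$. Then $(f_1,f_2,h)$ is a twisted complex.

Apply $\hom(U,-)$ to obtain a three-step complex. Its two short maps are cobordism maps. Its long map $m_2(h,\cdot)+m_3(f_2,f_1,\cdot)$ counts instantons over a path of broken metrics, from one broken along $-U\cup U_1$ to one broken along the sphere. For one such choice of metrics and path, Scaduto proves that the three-step complex is acyclic [Sc, §5].

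Any two choices are joined by paths of metrics on the two cobordisms and a disk of metrics on the composite. The side of the disk broken along the sphere contributes nothing. So the counts over these families give an isomorphism between the two three-step complexes. Thus $\hom(U,-)$ takes our twisted complex to an acyclic complex for every $U$. ∎

Recall that in a surgery triad, the bundles are given by a common cycle in the knot complement, with the core of the filling added in one of the three manifolds. Any one of the three may be chosen for this.

The operators $\mu(R)$ and $\mu(\mathrm{pt})$ commute with composition. So the idempotent completion splits orthogonally according to their generalized eigenvalues. We keep the summand for $(2g(R)-2,\,2)$. By the adjunction inequality [KM1, §7], an object vanishes there if $R$ compresses in it along a nonseparating curve.

A cut system gives an object as follows. Take its compression body and identify the other boundary component with $R$. Use the bundle dual to $w_X$ plus a vertical arc that starts in $F\setminus S$.

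Apply Lemma 2.2 to a nonseparating curve parallel to $R$, with the surface framing. The $0$-surgery vanishes. Using the different placements of the core, we see that changing the identification by a Dehn twist, or adding the curve to $w_X$, gives an isomorphic object. So the object depends only on the compression body and its character.

Now $Y_{01}$ is a closure of $M(X_0,X_1)$, which gives (A1). Axiom (A1-1) holds for every $w$, by the adjunction inequality and the computation for fibered manifolds [KM1, §7]. In (A1-2) the manifold is $\#^k(S^1\times S^2)$ minus a ball, with product 1-handles attached. Its homology has dimension $2^k$ if $w$ is even on all spheres [Sc, §7], and vanishes otherwise. Axiom (A2) is Lemma 2.2. Axiom (A3) follows from the independence of choices.

### 2.3. Heegaard Floer theory

We use the Fukaya category of the exact product tori $\mathbb T_X\subset\operatorname{Sym}^kS$ [Pe, Au]. The tori carry their Lie group spin structures [AM] and the local systems given by the signs. Only finitely many tori are needed in any one argument. Axioms (A1) and (A3) are standard, with (A1-1) from [Ju1].

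For (A2), consider the model computation in [OS, §4]; see [AM] for the triangle over $\mathbb Z$. The product of two consecutive top generators is counted by two triangles, each contributing $\pm1$. The boundary of the difference of their domains runs once around each of the three curves. So the remaining sign can be chosen to make them cancel. This gives a twisted complex over $\mathbb Z$, which is acyclic mod 2 by [OS]. All morphism complexes are finitely generated, so it is acyclic over $\mathbb Z_{(2)}$, and hence over $\mathbb C$.

We mark objects of this theory with a superscript $W$.

## 3. Arcs and modules

In this section, we fix a Floer-type theory and express it through modules over a finite category.

### 3.1. A fine system of arcs

Fix $k\ge3$ and $g\ge k+3$. Let $\Sigma$ have genus $g$ and one boundary component. Put $\Gamma=H_1(\Sigma)$, with intersection form $\omega$. Fix a cut system $\beta^0=(\beta^0_1,\dots,\beta^0_k)$. Fix also finitely many Dehn twists, closed under inversion, that generate the mapping class group. We call them **generators**.

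Write $\Sigma$ as a thickened trivalent graph $\Theta$ containing the $\beta^0_i$ as disjoint cycles. On each edge choose many parallel cocores, where "many" is relative to the data just fixed. They cut $\Sigma$ into rectangles and hexagons. In each region put a **stop** on one of the sides lying in $\partial\Sigma$. The stops divide $\partial\Sigma$ into intervals $J_1,\dots,J_N$.

Each side without a stop, oriented as $\partial\Sigma$, is an arrow from one cocore to another. This defines a quiver $Q$. A hexagon gives two arrows $a:u\to v$ and $c:v\to y$. Choose the stops, and the parities of the numbers of cocores, so that:

- the rectangle next to $v$ gives an arrow $b:v\to x$;
- every vertex of $Q$ other than these vertices $v$ is a source or a sink;
- if the hexagon meets $\beta^0_i$, then $u$ does not.

We call $\{a,b,c\}$ a **tripod**. The arrows $a,b$ lie consecutively on one interval. Every interval not of this form contains a single arrow. Each $\beta^0_i$ corresponds to a cycle $Q_i\subset Q$ whose arrows alternate in direction.

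Let $P$ be the set of $k$-element sets of vertices of $Q$. Write $s\le t$ if $t$ is obtained from $s$ by repeatedly moving an element along an arrow to an unoccupied vertex. Each element moves at most twice, and the cycles of $Q$ are long. So the set of arrows used is determined by $s$ and $t$. Let $D_s$ be the tuple of cocores in $s$.

A set of disjoint arcs with ends in $\bigcup J_j$ is a **forest** if the graph whose vertices are the intervals and whose edges are the arcs has no cycle. Any $k+1$ cocores form a forest. If arcs $e,e'$ have adjacent ends on an interval, let $e\#e'$ be the arc obtained by sliding one over the other.

Let $\mathcal X$ be the smallest class of $k$-arc forests that contains all $D_s$ and is closed under the following moves. In both, $G\cup\{e,e'\}$ is a forest in which $e,e'$ have adjacent ends.

- **(S1)** If $G\cup\{e\}$ and $G\cup\{e'\}$ are in $\mathcal X$, so is $G\cup\{e\#e'\}$.
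- **(S2)** If $G\cup\{e,e'\}$ is in $\mathcal X$, so is $G\cup\{e\#e',e'\}$.

**Lemma 3.1.** *The class $\mathcal X$ contains $\phi D_s$ for every generator $\phi$. It also contains every tuple $(e_1,\dots,e_k)$ in which $e_i$ is a cocore meeting $\beta^0_i$ or its image under the Dehn twist along $\beta^0_i$.*

*Proof.* On each edge of $\Theta$ outside a maximal tree, choose a **window**: a run of rectangles that contains no ends of a given forest $X$, and that $X$ crosses in parallel strands. Let $r$ be the total number of strands. We show by induction that $X\in\mathcal X$ if each window has at least $4^{r+1}$ rectangles. For the tuples in the statement, $r$ is bounded independently of the number of cocores, so this suffices.

Let $r=0$. In each window, cut $\Sigma$ along an arc joining the stops of two adjacent rectangles. This gives a disk containing $X$. The cocores missing the cuts form a spanning tree on the $N$ intervals.

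The forest $X$ extends to a spanning tree of disjoint arcs in the disk. Any two such trees are related by slides; this is the transitivity of the Hurwitz action on minimal factorizations of an $N$-cycle [Be]. By (S1) and (S2), a slide preserves the property that all $k$-element subsets of a tree lie in $\mathcal X$. Hence $X\in\mathcal X$.

Let $r>0$. Drag an outermost strand to an interval in the middle of its window, and break it there. This writes an arc of $X$ as $e\#e'$, and replacing that arc by both $e$ and $e'$ gives a forest. Each of the two tuples containing only one of $e,e'$ has fewer strands in a suitable half of the window. Apply induction and (S1). ∎

### 3.2. Closing up arcs

In each $J_j$ choose many disjoint subintervals, numbered by **levels** in the positive direction. For each level $i$, attach to $\Sigma$ a connected surface $H_i$ of large genus along the $N$ subintervals of that level. We call $H_i$ a **hub**, and the resulting surface $S$.

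A **lift** $\hat X$ of a forest at level $i$ is a cut system on $S$, with any signs, obtained in two steps. First push the ends of $X$ into the subintervals of level $i$. Then close up each arc through $H_i$, using disjoint arcs with connected complement. Cut systems contained in $\Sigma$ are called **closed**. Ordering by levels is the usual way to define wrapping [Au, GPS].

**Lemma 3.2.** *Suppose every curve of $X$ runs through a hub that $Y$ avoids, and $X$ has connected complement in each hub. Then $M(X,Y)$ and $M(Y,X)$ are handlebodies. If $SFH$ of one of them has dimension at most one over $\mathbb C$, then $SH$ has the same dimension.*

*Proof.* The curves of $X$ have disjoint dual arcs in the hubs, so their 2-handles cancel. What remains is a handlebody. For an irreducible sutured manifold, $SFH$ has positive rank if it is taut, and rank at least two if it is taut and not a product [Ju2, Theorems 1.4 and 9.7]. Apply (A1-1). ∎

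Suppose $X,X'$ are subsets of one set of disjoint arcs, and $\hat X$ has higher level than $\hat X'$. The generators of their diagram are the bijections $X\to X'$ in which each arc is fixed or moved along a positively oriented path in some $J_j$. If $X\cup X'$ is a forest, the total path is determined by $X$ and $X'$. We therefore have the following.

**(3.1)** There is exactly one generator if $X=X'$ is a forest. There is at most one if $X,X'$ are the two given tuples in (S1). There is none for $(D_s,D_t)$ unless $s\le t$.

**Lemma 3.3.** *Let $\hat X,\hat X'$ be lifts of the same forest at levels $i>j$. There is a **continuation morphism** $\hat X\to\hat X'$ that induces isomorphisms on $\operatorname{Hom}(Y,-)$ and $\operatorname{Hom}(-,Y)$ whenever $Y$ is closed or is a lift at a level outside $[j,i]$.*

*Proof.* Move the arcs from level $j$ to level $i$ one at a time. At each step choose an arc that lies beyond all other unmoved arcs at both of its ends. Such an arc exists because $X$ is a forest.

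The old and new closed-up curves meet once. One resolution of the crossing consists of the two closing arcs and two short arcs along $\partial\Sigma$. This gives a triad. With the convention of [Au], its morphism goes from the higher curve to the lower one. The third curve misses $Y$, so the third object has no morphisms to or from $Y$ by Lemma 3.2. Apply (A2) and compose. ∎

The three tuples in (S1) have lifts at any given level that form a triad. To see this, let the closing arcs of $e$ and $e'$ cross once next to their adjacent ends, and resolve the crossing so as to join those ends.

The two tuples in (S2) have lifts related by a handleslide. With matching signs these lifts are isomorphic. Indeed, a handleslide of $X_1$ over $X_2$ yields a curve disjoint from $X_1$, and in both of our theories the object depends only on the compression body and its character, by §2.2 and [AM]. We include this requirement in (A1-2) for a general theory.

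### 3.3. The pairing theorem

Choose lifts $\hat D_s$ at distinct levels among the highest ones, with $\hat D_s$ above $\hat D_t$ when $s<t$. Let $A$ be the category with objects $P$ and morphisms $A(s,t)=\hom(\hat D_s,\hat D_t)$ for $s<t$, together with identities.

Any cut system $Y$ avoiding the hubs of these lifts gives a module $\mathcal Y(Y)=\hom(\hat D_\bullet,Y)$. The functor $\mathcal Y$ is exact. For a forest, the module is independent of the lift by Lemma 3.3. Whenever we place objects at different levels below, we leave spare levels between them.

**Proposition 3.4.** *Let $X$ be a lift of a member of $\mathcal X$, or $\beta^0$ with any signs. Let $Y$ be closed, or a lift at a lower level. Then*
$$\hom(X,Y)\longrightarrow\hom_A(\mathcal Y(X),\mathcal Y(Y))$$
*is a quasi-isomorphism. Moreover $\mathcal Y(D_s)$ is the module represented by $s$.*

*Proof.* Let $X$ be a lower lift of $D_s$. Continuation $\hat D_s\to X$ gives a map $A(-,s)\to\mathcal Y(X)$. At $r<s$ it is a quasi-isomorphism by Lemma 3.3. At $s$ it is a nonzero map of lines. At all other $r$ both sides vanish, by (3.1). The Yoneda lemma and Lemma 3.3 now prove the claim for $X$.

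The claim passes along continuation morphisms and isomorphisms, and it satisfies two-out-of-three for triads. So it holds on $\mathcal X$.

Finally, $\beta^0_i$ forms a triad with a closed-up cocore meeting it and the Dehn twist of that curve. Replace the curves of $\beta^0$ one at a time and use Lemma 3.1. ∎

By (3.1), $\mathcal Y(X)$ has endomorphism algebra $\mathbb C$ for $X\in\mathcal X$, so it is indecomposable. This gives the following.

**(3.2)** In (S1), the third module is the cone of a nonzero morphism between the first two, and that morphism spans a one-dimensional space.

**Proposition 3.5.** *Each generator $\phi$ induces an autoequivalence $\phi_*$ of $\operatorname{Perf}(A)$ with $\phi_*\mathcal Y(X)\cong\mathcal Y(\phi X)$ for all forests and closed cut systems $X$. Consequently,*
$$\operatorname{Hom}_A(\mathcal Y(\alpha),\mathcal Y(\beta))\cong SH(M(\alpha,\beta),w)$$
*for all closed $\alpha,\beta$.*

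*Proof.* Take a second family of lifts $\hat D'_s$ at middle levels, in the same order. Let $A^\phi$ be the category defined like $A$ from the objects $\phi\hat D'_s$. By Lemma 3.1 and Proposition 3.4, $\mathcal Y$ embeds $A^\phi$ fully faithfully in $\operatorname{Perf}(A)$.

Apply Lemma 3.1 to $\phi^{-1}$ and transport the resulting moves by $\phi$. This shows that the image generates. We get an equivalence $\operatorname{Perf}(A^\phi)\simeq\operatorname{Perf}(A)$, which takes $\hom(\phi\hat D'_\bullet,X)$ to $\mathcal Y(X)$ for $X$ closed or of low level. The same holds for $\phi=1$, and (A3) identifies $A^1$ with $A^\phi$. Compose these three equivalences.

For the last statement, move $\alpha$ to $\beta^0$ and apply Proposition 3.4. ∎

In Heegaard Floer theory there is extra structure. Polygons between closed cut systems and lifts of distinct levels have multiplicity zero in the hubs. So $A^W$ and the modules of forests are graded by $\Gamma=\pi_1(\operatorname{Sym}^k\Sigma)$. The triangles (3.2) are homogeneous, because the relevant morphism spaces are one-dimensional. The functor $\phi_*$ covers the action of $\phi$ on $\Gamma$.

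Both propositions also hold when $\beta$ carries an arbitrary local system, since the proofs only resolve the first argument. The universal local system $\mathbb C[\Gamma_\beta]$ gives a $\Gamma$-graded module $\tilde{\mathcal Y}(\beta)$ with a commuting action of $\Gamma_\beta$.

## 4. Rigidity of the arc category

In this section, we prove that $A$ is a twist of $A^W$, in an essentially unique way.

### 4.1. Twistings

From now on, a **line** is a complex with one-dimensional homology. Lines form an infinite loop space $\mathrm{Pic}$ under tensor product. Its nonzero homotopy groups are $\pi_0=\mathbb Z_2$, $\pi_1=\mathbb C^*$, and $\pi_{2j+1}=\mathbb C$ for $j\ge1$. The inclusion of scalars and the logarithm split its identity component into Eilenberg–MacLane spaces. So, up to shift, local systems of lines on a connected space $Z$ are classified by
$$(\kappa_1,\kappa_3,\dots)\in H^1(Z;\mathbb C^*)\times\prod_{j\ge1}H^{2j+1}(Z;\mathbb C).$$

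Suppose $Z$ is the torus with fundamental group $H_2(M)$. Then this local system is the $\mathcal R$-module
$$\big(\mathcal O\otimes\Lambda^*V,\ \delta+\iota_{\kappa_3}+\iota_{\kappa_5}+\cdots\big),\qquad \xi\text{ acting by }\kappa_1(\xi)e^\xi. \tag{4.1}$$
It is the Koszul dual of the flat superconnection $d+\kappa_3+\kappa_5+\cdots$ with constant coefficients.

A **twisting** of $Z$ is a map $Z\to B\mathrm{Pic}$. It has a parity class in $H^1(Z;\mathbb Z_2)$. Twistings of zero parity are classified by
$$(b_2,b_4,\dots)\in H^2(Z;\mathbb C^*)\times\prod_{j\ge2}H^{2j}(Z;\mathbb C).$$
Two trivializations of a twisting differ by a local system of lines.

We need two concrete forms of this notion.

- A twisting of the nerve $|P|$ is a dg category $L$ on $P$ in which all $L(s,t)$ with $s\le t$ are lines and all compositions are quasi-isomorphisms. Put $(A^W\odot L)(s,t)=A^W(s,t)\otimes L(s,t)$.
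- A twisting of $\mathbb T=B\Gamma$ is a $\Gamma$-graded dg algebra $B$ whose pieces are lines and whose products are quasi-isomorphisms. For graded $E$, put $E\odot B=\bigoplus_hE_h\otimes B_h$.

The homology class of the arrows used defines a map $|P|\to\mathbb T$. The two meanings of $A^W\odot(-)$ agree under pullback along it.

**Lemma 4.1.** *The space $|P|$ has the homotopy type of a $k$-dimensional complex, and $H_j(|P|;\mathbb Z)\to H_j(\mathbb T;\mathbb Z)$ is an isomorphism for $j\le k$.*

*Proof.* The argument follows the usual computation for configuration spaces of graphs [ADK]. Write $P_j(Q')$ for the poset of $j$-element sets in a subquiver $Q'$. Let $e$ be an arrow outside the tripods. It runs from a source to a sink, so a chain using $e$ uses no other arrow at its ends. Hence
$$|P_j(Q')|=|P_j(Q'\setminus e)|\ \cup\ \big(|P_{j-1}(Q'\setminus\bar e)|\times[0,1]\big), \tag{4.2}$$
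glued along the two ends of the cylinder. Here $Q'\setminus\bar e$ omits the endpoints of $e$ as well.

We claim that $|P_j(Q')|$ is contractible when $Q'$ is a tree meeting at most one tripod and $0\le j\le\#Q'$. For a subtree of a tripod this is a direct check; $P_2$ of the whole tripod has a least element. Otherwise apply (4.2) to an arrow at a leaf. For $0<j<\#Q'$, it joins two contractible spaces by a contractible cylinder, by induction. The extreme cases are points.

Now apply (4.2) to one arrow in the middle of each edge of $\Theta$. The remaining trees correspond to the vertices $p$ of $\Theta$, and each has at least $k$ vertices. So $|P|$ is equivalent to a cube complex. Its chain complex is the weight $k$ part of
$$\mathbb Z[x_p]\otimes\Lambda[y_e],\qquad \partial y_e=x_p-x_{p'},$$
where $e=pp'$ runs over the edges of $\Theta$ and all variables have weight one. Cancelling a maximal tree gives homology $\Lambda^j\Gamma$ in each degree $j\le k$. The map to $\mathbb T$ takes each cube to the corresponding coordinate cell or collapses it, which proves the last assertion. ∎

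The torus splits stably into spheres, so $|P|$ is a stable retract of $\mathbb T$. Therefore every twisting and every local system of lines on $|P|$ extends to $\mathbb T$.

### 4.2. Intervals

An interval $[s,t]\subset P$ is a product of smaller intervals, one for each connected component of the set of arrows used. The possible factors are these.

- A single arrow gives an **edge**.
- The pairs $\{a,b\}$ and $\{a,c\}$ give chains of length two. We call $\{a,b\}$ **good** if $v$ is initially empty, and $\{a,c\}$ **good** if $v$ is initially occupied. Otherwise the chain is **bad**.
- A tripod gives a **hexagon**, the union of the chains $uv<uy<vy<xy$ and $uv<ux<vx<xy$. Both length-two subchains of the first are good. Both of the second are bad.

Suppose $E$ is a dg category on $P$ with morphisms only from smaller to larger elements. For $s<t$, form the bar complex
$$\operatorname{Bar}_E(s,t)=\bigoplus_{s=r_0<\dots<r_m=t}E(r_0,r_1)[1]\otimes\cdots\otimes E(r_{m-1},r_m)[1].$$
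Let $\operatorname{Lat}_E(s,t)$ be its quotient by the term $m=1$, shifted so that composition is a chain map $\operatorname{Lat}_E(s,t)\to E(s,t)$. The complex $\operatorname{Lat}_E(s,t)$ depends only on proper subintervals. Extending an $A_\infty$-structure from the proper subintervals to $[s,t]$ amounts to choosing a complex $E(s,t)$ and such a chain map.

For a twisting $L$, the complex $\operatorname{Lat}_L(s,t)$ computes the homology of the open interval with coefficients in a local system of lines. Each $r$ in the open interval gives a **point class** $L(s,r)\otimes L(r,t)$.

For the trivial twisting, $\operatorname{Bar}$ is a line for an edge or a hexagon and is acyclic for a chain of length two. By the Künneth formula, the open interval is therefore acyclic if some factor is a chain of length two. It is disconnected only when $[s,t]$ is a square or a hexagon.

Composing the $A^W$-factors gives a map
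$$\theta:\operatorname{Lat}_{A^W\odot L}(s,t)\longrightarrow A^W(s,t)\otimes\operatorname{Lat}_L(s,t).$$

**Lemma 4.2.** *The complex $A^W(s,t)$ is acyclic if $[s,t]$ has a bad factor. Otherwise it is a line, and the following hold.*

1. *If $[s,t]$ is not an edge, there is $r$ covering $s$ such that $A^W(s,r)\otimes A^W(r,t)\to A^W(s,t)$ is nonzero on homology. For a square, both choices of $r$ work. For a hexagon, the product along the first chain and the Massey product along the second are nonzero.*
2. *The map $\theta$ is a quasi-isomorphism for every twisting $L$ defined on the proper subintervals of $[s,t]$.*

*Proof.* Mod 2, $A^W$ is the strands algebra of our arc system [Au, Proposition 11]. A basis consists of the bijections in which each element stays fixed, moves along one arrow, or moves along $a$ and then $b$. The only differential comes from the element $\sigma$ that moves $u$ to $x$ past a fixed $v$. Its boundary is the product of $b$ followed by $a$.

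On an interval, this algebra is the tensor product of the algebras of the factors. An edge, a good chain and a hexagon each have one generator from bottom to top. A bad chain has none, or two that cancel. The generator for the hexagon is the product along the first chain. It also equals $\sigma$ followed by $c$, so it is the Massey product along the second chain. This proves the first assertion and (1) mod 2.

Take $L$ trivial. For an edge or a good chain, $\theta$ is a termwise quasi-isomorphism. The same is true on the first component of the open hexagon. On the second component both sides are lines, and $\theta$ is the Massey product. The general case follows from the Künneth formula for $\operatorname{Bar}$. Also by the Künneth formula, products across distinct factors are nonzero. All complexes have finitely generated homology over $\mathbb Z$, so these statements pass from $\mathbb F_2$ to $\mathbb Z_{(2)}$, and then to $\mathbb C$.

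Now let $L$ be arbitrary. It is a twisting of the suspension of the open interval. If the open interval is acyclic, this suspension is contractible, so $L$ is trivial. For a single hexagon, $L$ is trivial on the part belonging to each component, and $\theta$ splits over the components.

In the remaining case there are at least two factors, all edges or hexagons. Choose $r$ with $[s,t]\cong[s,r]\times[r,t]$ a nontrivial splitting into factors. The chains avoiding $r$ form a subcomplex of $\operatorname{Lat}$, with quotient $\operatorname{Bar}(s,r)\otimes\operatorname{Bar}(r,t)$ up to shift. On the quotient $\theta$ is a quasi-isomorphism, since $L$ is trivial on the closed intervals $[s,r]$ and $[r,t]$.

By the Künneth formula, the open interval with $r$ removed is acyclic. So $L$ is trivial on the part that defines the subcomplex. There $\theta$ agrees with the untwisted map, which is a quasi-isomorphism by two-out-of-three. This proves (2). ∎

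**Lemma 4.3.** *The dimension statement and term (1) of Lemma 4.2 hold for $A$, with the same choices of $r$.*

*Proof.* The dimensions agree by Lemma 3.2. If $r$ covers $s$, then by (3.2) the cone of $\mathcal Y(D_s)\to\mathcal Y(D_r)$ is $\mathcal Y(X)$, for a forest $X\in\mathcal X$ that does not depend on the theory. The product in (1) is nonzero exactly when $\operatorname{Hom}(\mathcal Y(X),\mathcal Y(D_t))=0$. By Proposition 3.4 and Lemma 3.2, this vanishing passes from Heegaard Floer theory to ours.

For the second chain $s<r<r'<t$ of a hexagon, let $X$ and $X'$ be the cones of the first and last steps. The complex of morphisms from $\mathcal Y(X)$ to $\mathcal Y(X')$ is the cone of the Massey product $A(r,r')\to A(s,t)$, because $A(s,r')$ and $A(r,t)$ are acyclic. Its acyclicity passes to our theory in the same way. ∎

### 4.3. Comparisons

A **comparison** is a twisting $B$ of $\mathbb T$ together with an equivalence
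$$\Psi:\operatorname{Perf}(A^W\odot B)\to\operatorname{Perf}(A)$$
that takes each representable module to the corresponding one, up to shift.

**Theorem 4.4.** *A comparison exists. Given two comparisons, there is an equivalence between their twistings over $|P|$ that carries one functor to the other.*

*Proof.* We show that the space of pairs consisting of a twisting $L$ of $|P|$ and an equivalence $A^W\odot L\simeq A$ fixing objects is contractible. The theorem then follows from Lemma 4.1, since shifts of objects can be absorbed into $L$.

We induct on intervals. Suppose the pair is given on all proper subintervals of $[s,t]$. It identifies $\operatorname{Lat}_{A^W\odot L}(s,t)$ with $\operatorname{Lat}_A(s,t)$. An extension to $[s,t]$ consists of:

- a line $\ell$;
- a map $m:\operatorname{Lat}_L(s,t)\to\ell$ that is nonzero on every point class;
- a quasi-isomorphism $f:A^W(s,t)\otimes\ell\to A(s,t)$;
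- a homotopy from $f(1\otimes m)\theta$ to the composition map $\operatorname{Lat}_A(s,t)\to A(s,t)$.

It suffices to show that these data form a contractible space.

Suppose $[s,t]$ has a bad factor. Then $A(s,t)$ and $A^W(s,t)$ are acyclic, so the last two items are contractible choices. The open interval is acyclic, so $\operatorname{Lat}_L(s,t)$ is a line, spanned by any point class. Thus $m$ must be a quasi-isomorphism, and $(\ell,m)$ is a contractible choice.

Otherwise $A(s,t)$ and $A^W(s,t)$ are lines, and $(\ell,f)$ is a contractible choice. Since $\theta$ is a quasi-isomorphism, $m$ together with the homotopy is also a contractible choice. It remains to check that this $m$ is nonzero on point classes.

Point classes in one component of the open interval are nonzero multiples of each other. If the open interval is connected, take $r$ as in Lemma 4.2(1). The product through $r$ is nonzero in both $A^W$ and $A$, so $m$ is nonzero on the point class at $r$. For a square or a hexagon, Lemma 4.3 shows that the composition map of $A$ is nonzero on each of the two components. Hence so is $m$. ∎

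**Lemma 4.5.** *Every comparison takes $\mathcal Y^W(X)\odot B$ to $\mathcal Y(X)$ for all $X\in\mathcal X$.*

*Proof.* The functor $-\odot B$ is exact on graded modules and preserves the dimensions of morphism spaces. So (3.2) holds on both sides of $\Psi$. The cone of a nonzero element of a one-dimensional space is unique up to isomorphism. Induct over (S1) and (S2). ∎

In particular, for a generator $\phi$, Lemma 3.1 shows that
$$\big(\phi^*B,\ \Psi^\phi=\phi_*^{-1}\Psi\phi^W_*\big)$$
is again a comparison.

## 5. The twist and the triple intersection form

In this section, we follow closed cut systems through a comparison and compute the resulting local systems.

### 5.1. Closed cut systems

A trivialization $c$ of $B$ over $\mathbb T_\beta$ is a line that is a module over $B_\beta=\bigoplus_{h\in\Gamma_\beta}B_h$. It defines a module
$$\mathcal Y^W(\beta,c)=(\tilde{\mathcal Y}(\beta)\odot B)\otimes_{B_\beta}c .$$

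For closed $\alpha,\beta$, put $M=M(\alpha,\beta)$ and $\Gamma_0=\Gamma_\alpha\cap\Gamma_\beta=H_2(M)$. The homotopy fiber product of $\mathbb T_\alpha$ and $\mathbb T_\beta$ over $\mathbb T$ has one component $B\Gamma_0$ for each spin$^c$ structure $\mathfrak s$. Trivializations $c,c'$ over the two tori differ on that component by a local system of lines $\kappa_{\mathfrak s}$.

**Lemma 5.1.** *We have*
$$\hom\big(\mathcal Y^W(\alpha,c),\mathcal Y^W(\beta,c')\big)\simeq\bigoplus_{\mathfrak s}\underline{SFC}(M,\mathfrak s)\otimes_{\mathcal R}\kappa_{\mathfrak s}.$$

*Proof.* The group $\Gamma$ acts on graded $A^W$-modules by shifting the grading. This gives a local system of categories over $\mathbb T$. Modules over $A^W\odot B$ form the colimit of its twist by $B$, and our two modules are pushforwards of sections over $\mathbb T_\alpha$ and $\mathbb T_\beta$.

By adjunction and base change, that is, by Mackey's formula, the left side is
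$$\prod_{\mathfrak s}C^*(\Gamma_0;E_{\mathfrak s}\otimes\kappa_{\mathfrak s}).$$
Here $E_{\mathfrak s}$ is the complex of graded maps from $\tilde{\mathcal Y}(\alpha)$ to the corresponding shift of $\tilde{\mathcal Y}(\beta)$. Sums and products of these shifts agree, because only finitely many are nonzero in each degree.

The complex $E_{\mathfrak s}$ does not involve $B$. Since $\Gamma_0$ is a summand of $\Gamma_\beta$, we can extend $\kappa_{\mathfrak s}$ to a local system on $\mathbb T_\beta$. Apply the same formula with $B$ trivial. It shows that our factor is the $\mathfrak s$-summand of the untwisted morphism complex, with this local system on $\beta$. The pairing theorem of §3.3 identifies that summand with $\underline{SFC}(M,\mathfrak s)\otimes_{\mathcal R}\kappa_{\mathfrak s}$. ∎

Suppose $\alpha,\beta$ define the same compression body. Then $\underline{SFC}$ is quasi-isomorphic to the trivial module $\mathbb C$, supported in the torsion spin$^c$ structure $\mathfrak s_0$. By (4.1) we obtain the following.

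**(5.1)** In this case the homology in Lemma 5.1 has dimension $2^k$ only if $\kappa_{\mathfrak s_0}$ is trivial.

**Lemma 5.2.** *For every comparison and every closed $\beta$, with any signs, there is a trivialization $c_\beta$ with $\Psi\mathcal Y^W(\beta,c_\beta)\cong\mathcal Y(\beta)$. It is unique up to equivalence and shift.*

*Proof.* First let $\beta=\beta^0$. The diagram $(\hat D_s,\beta^0)$ has one generator if $s$ has exactly one element on each cycle $Q_i$, and none otherwise. These $s$ form an upward closed subset $\Pi\subset P$. It is a product of $k$ zigzag cycles, so $|\Pi|\simeq\mathbb T_{\beta^0}$. All its intervals are products of edges. Thus $A^W\odot B$ and $A$ restrict to twistings of $|\Pi|$, and $\Psi$ identifies them.

By Lemma 3.2, $\mathcal Y(\beta^0)$ is a line on $\Pi$ and vanishes elsewhere. The cone of a covering relation in $\Pi$ is a forest with an arc disjoint from $\beta^0$. Hence every covering relation acts by a quasi-isomorphism. So $\mathcal Y(\beta^0)$ is a trivialization of $A|_\Pi$, and likewise $\mathcal Y^W(\beta^0)$ is a trivialization of $A^W|_\Pi$. Their ratio is the required trivialization of $B$.

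The result for $\beta$ and the comparison $\Psi^\phi$ gives the result for $\phi\beta$ and $\Psi$. So existence follows by induction on word length. Uniqueness follows from (A1-2) and (5.1). ∎

The parity class of $B$ therefore vanishes on every $\Gamma_\beta$, so it is zero. Changing the extension from $|P|$ to $\mathbb T$, we may assume that $b_j=0$ for $j>k$. Then $\phi^*B$ has the same two properties.

By Theorem 4.4 and Lemma 4.1, $\phi^*B$ and $B$ have the same classes. Moreover, the equivalence between them over $|P|$ extends to $\mathbb T$, because local systems of lines extend. This equivalence carries $\Psi^\phi$ to $\Psi$. By uniqueness in Lemma 5.2, it carries $\phi^*c_{\phi\beta}$ to $c_\beta$ for all $\beta$ at once.

Let $\kappa(\alpha,\beta,\mathfrak s)$ be the class of the local system defined by $c_\alpha$ and $c_\beta$. We have shown that $\kappa$ is equivariant under the mapping class group, and that the classes $b_j$ are invariant under $Sp(2g,\mathbb Z)$. Invariant theory gives $b_2=q^{\omega}$ for some $q\in\mathbb C^*$, and $b_{2j}\in\mathbb C\,\omega^j$ for $j\ge2$.

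Changing $\mathfrak s$ by $h\in\Gamma$ changes $\kappa_{j}$ by the restriction to $\Gamma_0$ of $\pm\iota_hb_{j+1}$. Since $\Gamma_0$ is isotropic, this is zero for $j\ge3$. For $j=1$ it is the character $q^{\pm\omega(h,\cdot)}$.

The number $\langle c_1(\mathfrak s),\xi\rangle$ is the Maslov index of the annulus obtained by moving a path from $\mathbb T_\alpha$ to $\mathbb T_\beta$ around the loop $\xi$. It is even, it adds under concatenation of paths, and it changes by $\pm2\omega(h,\xi)$ when $\mathfrak s$ changes by $h$. After replacing $q$ by $q^{-1}$ if necessary, we can therefore write
$$\kappa_1(\alpha,\beta,\mathfrak s)=q^{c_1(\mathfrak s)/2}\,\bar\kappa_1(\alpha,\beta),$$
with $\bar\kappa_1$ independent of $\mathfrak s$.

### 5.2. Equivariant cocycles

In the next proposition all signs are $+1$, and we write all groups additively. A **cocycle of degree $j$** assigns to each pair $(\alpha,\beta)$ an alternating $j$-form $f(\alpha,\beta)$ on $\Gamma_\alpha\cap\Gamma_\beta$. The values lie in $\mathbb C^*$ if $j=1$ and in $\mathbb C$ otherwise. We require:

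1. $f(\alpha,\beta)+f(\beta,\beta')=f(\alpha,\beta')$ on the common sublattice;
2. $f$ is equivariant under the mapping class group;
3. $f(\alpha,\beta)=0$ if $\alpha,\beta$ define the same compression body.

The classes $\bar\kappa_1,\kappa_3,\kappa_5,\dots$ are cocycles. Condition (1) holds by construction, (2) was proved above, and (3) follows from (A1-2) and (5.1).

The form $\tau_{M(\alpha,\beta)}$ is also a cocycle. To check (1), represent three common classes by generic multicurves in $\Sigma$, and fill them by surfaces in each compression body. Then $\tau_{M(\alpha,\beta)}=n_\alpha-n_\beta$, where $n$ counts the triple points in one compression body. This cocycle is nonzero, as a stabilized diagram of $T^3$ shows.

**Proposition 5.3.** *Every cocycle of degree $3$ is a multiple of $\tau$. Every cocycle of degree $1$, or of odd degree at least $5$, is zero.*

*Proof.* We begin with an observation.

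**(5.2)** If $\alpha$ and $\beta$ share some curves, then $f(\alpha,\beta)$ vanishes on their span.

Indeed, $\beta=\phi\alpha$ for some $\phi$ in the mapping class group of $\Sigma$ cut along the shared curves. By (1) and (2), the restriction of $f(\alpha,\phi\alpha)$ to their span is a homomorphism in $\phi$. The cut surface has genus at least three, so this group is perfect [FM, §5.1].

*Degree one.* Let $\xi\in\Gamma_\alpha\cap\Gamma_\beta$ be primitive. After handleslides, both $\alpha_1$ and $\beta_1$ represent $\xi$. By (5.2), the value $f(\alpha,\beta)(\xi)$ depends only on these two curves.

Suppose they cobound a subsurface of genus one. Add a nonseparating curve inside it and $k-2$ curves outside it. The two resulting cut systems define the same compression body, so the value is trivial.

Any two homologous nonseparating curves on a closed surface of genus at least three are joined by a sequence of such curves, with consecutive ones disjoint [Pu]. The same then holds in $\Sigma$, since pushing a curve across the capping disk gives a disjoint homologous curve. Each step subdivides into steps of genus one. Hence $f=0$.

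*Odd degree $j\ge3$.* For $\psi$ in the Torelli group $\mathcal I$, put $f_\beta(\psi)=f(\beta,\psi\beta)$. By (1) and (2), $f_\beta$ is a homomorphism on $\mathcal I$, and it is unchanged when $\beta$ is moved by $\mathcal I$. Cut systems with the same span are related by handleslides and $\mathcal I$. So $f_\beta$ depends only on $\Gamma_\beta$.

Johnson's theorem [Jo] says that $H_1(\mathcal I;\mathbb Q)\cong\Lambda^3\Gamma\otimes\mathbb Q$ equivariantly. Thus $f_\beta$ is a linear map
$$\Lambda^3\Gamma\otimes\mathbb C\to\Lambda^j\Gamma_\beta^*\otimes\mathbb C,$$
equivariant under the stabilizer of $\Gamma_\beta$ in $Sp(2g,\mathbb Z)$.

Take a symplectic basis $x_i,y_i$ with $x_1,\dots,x_k$ a basis of $\Gamma_\beta$. Consider the sign changes $(x_i,y_i)\mapsto(-x_i,-y_i)$ for $i\le k$. A monomial in the source is odd under at most three of them, and a monomial in the target is odd under exactly $j$. So $f_\beta=0$ for $j\ge5$.

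For $j=3$, only monomials with three distinct indices at most $k$ survive. The transvections $y_i\mapsto y_i+x_i$ act trivially on the target, so any of these monomials containing some $x_i$ maps to zero. Permuting indices, we see that $f_\beta$ is determined by one scalar.

It remains to show that $f=0$ if all $f_\beta$ vanish. Given $\alpha$ and $\beta$, handleslide so that their first curves represent the same basis of $\Gamma_\alpha\cap\Gamma_\beta$. Some $\psi\in\mathcal I$ carries these curves of $\beta$ to those of $\alpha$. Then
$$f(\alpha,\beta)=f(\alpha,\psi\beta)-f_\beta(\psi)=0$$
by (5.2). So the cocycles of degree three form a space of dimension at most one, which $\tau$ spans. ∎

**Lemma 5.4.** *If $\beta^\epsilon$ denotes $\beta$ with sign character $\epsilon$, then $c_{\beta^\epsilon}$ differs from $c_\beta$ by the ordinary local system $\epsilon$.*

*Proof.* Let $\rho$ be the ratio. By (A1-2) and (5.1), it depends only on the compression body and $\epsilon$. Every element of $GL(\Gamma_\beta)$ is induced by a mapping class preserving the compression body. So, by equivariance, $\rho$ is invariant under the stabilizer of $\epsilon$ in $GL(\Gamma_\beta)$.

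Invariance under $-1$ kills the higher classes of $\rho$ and makes its character take values $\pm1$. The only invariant characters of this kind are $1$ and $\epsilon$. If $\epsilon\ne1$, then (A1-2) excludes the first. ∎

### 5.3. Proofs of the main results

*Proof of Theorems 1.5 and 1.2.* Attaching product 1-handles changes neither side of the formula. After attaching them and stabilizing, any finite collection of triples $(M,\gamma,w)$ has diagrams $(\alpha,\beta^\epsilon)$ on one surface $\Sigma$, with one value of $k$.

Combine Proposition 3.5, Lemmas 5.1, 5.2 and 5.4, and Proposition 5.3. They show that $SH(M,\gamma,w)$ is the homology of $\bigoplus_{\mathfrak s}\underline{SFC}(M,\mathfrak s)\otimes_{\mathcal R}\kappa_{\mathfrak s}$, where $\kappa_{\mathfrak s}$ is the module (4.1) with
$$\kappa_1(\xi)=(-1)^{w\cdot\xi}\,q^{\langle c_1(\mathfrak s),\xi\rangle/2},\qquad\kappa_3=\lambda'\tau_M,\qquad\kappa_j=0\quad(j\ge5).$$
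The constants $q,\lambda'$ are the same for the whole collection. All the $\kappa_{\mathfrak s}$ have the same parity, because $B$ has zero parity class.

Next we remove $q$. The complex $\underline{SFC}(M,\mathfrak s)$ has a Maslov $\mathbb Z$-grading in which $\xi$ has degree $\pm\langle c_1(\mathfrak s),\xi\rangle$. Rescale each element by a square root of $q$ raised to its degree. This removes the factor $q^{c_1(\mathfrak s)/2}$ and replaces $\partial$ by $\zeta\partial$, with $\zeta^2=q^{\pm1}$. Rescaling $\Lambda^*V$ by its degree then turns the differential into
$$\zeta\big(\partial+\delta+\zeta^2\lambda'\iota_{\tau_M}\big).$$
So $\lambda=\zeta^2\lambda'$ works for the finite collection.

Finally we find one constant for all triples. Regard $\lambda$ as a variable. The commutator of $D_\lambda$ with exterior multiplication by $z_i$ is $z_i$ plus a nilpotent operator. So each $z_i$ acts nilpotently on homology, and the homology is finitely generated over $\mathbb C[\lambda]$. The complex is flat over $\mathbb C[\lambda]$. Hence the graded dimension of $H_*(C_\lambda)$ is constant outside a finite set of values.

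For each triple, the set of $\lambda$ that work is therefore finite or cofinite. Every finite intersection of these sets is nonempty, and there are countably many triples. Since $\mathbb C$ is uncountable, the whole intersection is nonempty. This proves Theorem 1.5. Theorem 1.2 follows by §2.2. ∎

*Proof of Corollary 1.3.* If $c_1(\mathfrak s)=0$, the Maslov and exterior degrees give a bounded $\mathbb Z$-grading. In it $\partial+\delta$ has degree $-1$ and $\iota_{\tau_M}$ has degree $-3$. The associated filtration proves (1).

For (2), the case $c_1(\mathfrak s)=0$ is immediate. Otherwise write $\tau_M=c_1(\mathfrak s)\wedge\nu$. The Maslov degree acts on $\mathcal R$ as a derivation, which extends to $\mathcal O$ as differentiation along $\pm c_1(\mathfrak s)$. This gives an operator $\nabla$ on the summand with
$$[\nabla,\partial]=-\partial,\qquad[\nabla,\delta]=\pm\iota_{c_1(\mathfrak s)}.$$

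The operator $\iota_\nu$ is even and nilpotent, and it commutes with $\partial$, $\delta$ and $\nabla$. Conjugation by $\exp(\mp\lambda\iota_\nu\nabla)$ therefore takes $D_\lambda$ to
$$\eta\partial+\delta=\eta(\partial+\eta^{-1}\delta),\qquad\eta=e^{\pm\lambda\iota_\nu}.$$
The substitution $\iota_i\mapsto\eta^{-1}\iota_i$ is an automorphism of the exterior algebra generated by the $\iota_i$, and $\Lambda^*V$ is free of rank one over that algebra. So $\partial+\eta^{-1}\delta$ is conjugate to $\partial+\delta$. Multiplying by the commuting unit $\eta$ changes neither kernel nor image. This proves (2).

If $b_2(M)\le3$ and $c_1(\mathfrak s)\neq0$, the kernel of $c_1(\mathfrak s)$ has dimension at most two, so (2) applies. Together with (1), this proves (3). ∎
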